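\documentclass[11pt, a4paper]{amsart}
\usepackage{amssymb, amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true, citecolor=blue, linkcolor=blue]{hyperref}

\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\BB{\mathcal{B}}
\def\HH{\mathcal{H}}
\def\TT{\mathcal{T}}
\def\Cay{\operatorname{Cay}}
\def\girth{\operatorname{girth}}
\def\tr{\operatorname{tr}}
\def\id{\operatorname{id}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[On weak containment for Furstenberg and Poisson boundaries]{On weak containment for Furstenberg and Poisson boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
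A discrete group is exact precisely when it acts amenably on its Furstenberg boundary. We show that amenability cannot be replaced here by equality of the full and reduced crossed products. We construct a finitely generated, residually finite, non-exact group $G$ for which $C(\partial_FG)\rtimes_{\max}G=C(\partial_FG)\rtimes_rG$. The same equality holds for the Poisson boundary of every non-degenerate random walk on $G$. The group is an extension of a graphical small cancellation group by a direct sum of finite normal subgroups, and the proof rests on a Fej\'er--Riesz theorem with uniform bounds.
\end{abstract}

\maketitle

\section{Introduction}\label{sec: intro}
\noindent An action of a discrete group $G$ on a compact space $X$ has the \emph{weak containment property} if the canonical surjection $C(X)\rtimes_{\max}G\to C(X)\rtimes_rG$ is injective. Amenable actions have this property, and for the one-point space the converse is Hulanicki's theorem. Matsumura \cite{Mat} proved the converse for all actions of exact groups on compact spaces, see also \cite{BEW2}. For \'etale groupoids it fails. Willett \cite{Wil2} found a counterexample among the group bundles of Higson, Lafforgue and Skandalis \cite{HLS}, and Alekseev and Finn-Sell \cite{AF} found a principal one.

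In view of Matsumura's theorem, the issue for group actions is whether weak containment can detect exactness. This question is raised by Anantharaman-Delaroche in \cite[\S 4]{AD}, where two canonical $G$-spaces are discussed: the Stone--\v{C}ech compactification $\beta G$ and the Furstenberg boundary $\partial_FG$. Exactness of $G$ is equivalent to amenability of the action on $\beta G$, see \cite[Chapter 5]{BO}. Kalantar and Kennedy \cite{KK} proved that it is also equivalent to amenability of the action on $\partial_FG$. On the coarse geometric side, Fu, Li and Zhang \cite{FLZ} have recently shown that weak containment for Roe algebras does detect property A, and hence exactness. One might therefore expect that a group is exact as soon as its action on $\partial_FG$ has the weak containment property.

In this paper we show that this is not so. Our main result, Theorem~\ref{thm: Furstenberg}, provides a finitely generated, residually finite, non-exact group $G$ with
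\[
C(\partial_FG)\rtimes_{\max}G=C(\partial_FG)\rtimes_rG.
\]
For the same group, weak containment holds for the Poisson boundary of every non-degenerate random walk, see Theorem~\ref{thm: Poisson}.

As in \cite{Wil2} and \cite{AF}, the reduced norm is made large by using a theorem of Lubotzky and Shalom \cite{LS}, which says that the finite quotients of a free group compute its full $C^*$-norm. In those papers the unit space is built for the purpose. For the Furstenberg boundary no such freedom exists, since the space is dictated by the group. Moreover, it is extremally disconnected, so one cannot treat a dense sequence of elements one at a time. All of the approximation must be built into the group, and it must be uniform in the coefficient functions.

We start from a non-exact small cancellation group $Q$ of the type constructed by Osajda \cite{Osa1, Osa2}. We then form an extension $1\to N\to G\to Q\to 1$ in which every relator graph of $Q$ is unwrapped to a very deep finite cover. The kernel $N$ is a direct sum of finite normal subgroups of $G$. It is therefore invisible on the boundary, and only one finite normal subgroup is relevant at any given scale. The inductive choice of relators follows \cite{Osa2}, and the extension is a diagonal product in the spirit of B.~H.~Neumann \cite{Neu}. Locally finite extensions of Osajda's groups were used earlier, for a different purpose, by Arzhantseva and Tessera \cite{AT}.

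The paper has five further sections. Section~\ref{sec: sc} recalls the small cancellation theory that we need and produces a partition of unity on $Q$ adapted to the relators. Section~\ref{sec: covers} contains a Fej\'er--Riesz theorem for deep covers of a finite graph. The group $G$ is defined in Section~\ref{sec: group}. In Section~\ref{sec: wc} we prove weak containment for all commutative $G$-injective algebras on which $N$ acts trivially, and in Section~\ref{sec: applications} we apply this to Furstenberg and Poisson boundaries.

\section{Some results on graphical small cancellation groups}\label{sec: sc}
\noindent Connected graphs carry the path metric, and $B(v,r)$ denotes the closed ball of radius $r$ about a vertex $v$. Let $F$ be the free group on a finite set $S$. The Cayley graph of a quotient of $F$ has an edge labelled $s$ from $x$ to $xs$ for each $s\in S$, so the word metric $d(x,y)=|x^{-1}y|$ is left invariant. A path is \emph{reduced} if it does not backtrack. A labelling of a graph by $S$ is reduced if reduced paths carry freely reduced words. Such a labelling identifies the fundamental group at a base vertex with a subgroup of $F$, and it lifts to every cover.

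\subsection{The relators}\label{subsec: relators}~\\
By \cite{Osa1}, in the form stated in \cite[\S 3]{Osa2}, there are a finite set $S$ and finite connected graphs $\Lambda_1,\Lambda_2,\dots$ with reduced labellings by $S$ such that the following hold, where $\ell_n:=\girth(\Lambda_n)/24$.
\begin{enumerate}
\item[(S1)] The $\Lambda_n$ are regular of a fixed degree at least $3$, and $\ell_n\geq 1$.
\item[(S2)] The label of a reduced path of length at least $\ell_n$ in $\Lambda_n$ is not read along any other path in $\bigsqcup_m\Lambda_m$.
\end{enumerate}
We fix these graphs for the rest of the paper.

\begin{definition}\label{def: admissible}
A cover $\Theta_n$ of $\Lambda_n$ is \emph{admissible} if it is the $\Z/2$-homology cover of a finite connected normal cover of $\Lambda_n$, and $g_n:=\girth(\Theta_n)$ satisfies $g_n\geq 24n\ell_n$.
\end{definition}

\noindent An admissible cover is normal, and all of its closed paths have even length. Given admissible covers $\Theta_n$ with base vertices, we write $K_n\leq F$ for the fundamental group of $\Theta_n$ and put
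\[
Q_0:=F,\qquad Q_n:=F/\langle\!\langle K_1,\dots,K_n\rangle\!\rangle,\qquad Q:=F/\langle\!\langle K_1,K_2,\dots\rangle\!\rangle .
\]
The group $Q_n$ only involves $\Theta_1,\dots,\Theta_n$. By (S2) and normality, pieces in $\Theta_n$ have length less than $\ell_n$. Hence these presentations satisfy the condition called $C'(1/24)$ in \cite{Osa2} and $Gr'(1/24)$ in \cite{GS}.

Let $Y$ be the Cayley graph of $Q$ or of some $Q_k$. It is bipartite. A \emph{copy of index $n$} is the image $C$ of a label-preserving map from a relator $\Theta_n$ to $Y$, and we write $g(C):=g_n$ and $\ell(C):=\ell_n$. Copies have the following properties.
\begin{enumerate}
\item[(C1)] The map $\Theta_n\to C\subset Y$ is an isometric embedding, and $C$ is convex.
\item[(C2)] If $C\neq C'$ are copies, then every reduced path in $C\cap C'$ has length less than $\ell(C)$.
\end{enumerate}
For (C1) see \cite[\S 2]{GS}. For (C2), suppose there were a common reduced path of length at least $\ell(C)$. By (S2), the indices of $C$ and $C'$ agree, and the two preimages of the path in $\Theta_n$ differ by a deck transformation over $\Lambda_n$. The two maps $\Theta_n\to Y$ then differ by this deck transformation, so $C=C'$.

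A \emph{simple bigon} is a pair of distinct geodesics that have the same initial vertex, the same terminal vertex, and no other vertex in common.

\begin{lemma}\label{lem: ladder}
Let $\alpha,\beta$ be a simple bigon in $Y$. Then there are distinct copies $C_1,\dots,C_k$ and decompositions $\alpha=\alpha_1\cdots\alpha_k$ and $\beta=\beta_1\cdots\beta_k$ such that $\alpha_i$ and $\beta_i$ lie in $C_i$ and have length greater than $g(C_i)/3$.
\end{lemma}
\begin{proof}
Fill the simple closed path $\alpha\beta^{-1}$ with a diagram that is reduced in the sense of \cite[\S 2]{GS}. It is a disc, its interior arcs are pieces, and the boundary of each face maps to a simple closed path in a copy. Adjacent faces map to different copies. A geodesic subpath of the boundary of a face has at most half the length of that boundary, so the diagram is a $(3,7)$-bigon.

By Strebel's classification (\cite{Str}, as stated in \cite[\S 2]{GS}), the diagram is a chain of faces $\Pi_1,\dots,\Pi_k$, where $\partial\Pi_i$ consists of a subpath $\alpha_i$ of $\alpha$, a subpath $\beta_i$ of $\beta$, and at most two interior arcs. Let $C_i$ be the copy belonging to $\Pi_i$. Since $|\beta_i|\leq|\partial\Pi_i|/2$, we get
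\[
|\alpha_i|\geq |\partial\Pi_i|/2-2\ell(C_i)>g(C_i)/3,
\]
and likewise for $\beta_i$. If $C_i=C_j$ with $j>i+1$, then $\alpha_{i+1}$ lies in $C_i$ by convexity, contrary to (C2).
\end{proof}

\begin{lemma}\label{lem: separable}
Let $\Theta_1,\dots,\Theta_n$ be admissible and let $L\leq K_n$ have finite index. Then there is a homomorphism $\psi$ from $F$ onto a finite group such that $K_n\cap\ker\psi\subset L$, and such that $\psi$ factors through a homomorphism on $Q_{n-1}$ that is injective on the ball $B(1,n)$.
\end{lemma}
\begin{proof}
By \cite[Lemma 2.3]{Osa2}, the hyperbolic group $Q_{n-1}$ acts properly and cocompactly on a CAT(0) cube complex. By the theorems of Agol \cite{Ago} and Haglund and Wise \cite{HW}, every quasiconvex subgroup of such a group is closed in the profinite topology. In particular, $Q_{n-1}$ is residually finite.

We claim that the label of a reduced path in $\Lambda_n$ is a geodesic word in $Q_{n-1}$. Suppose not, and read a shortest counterexample along a path $\gamma e$ in $\Cay(Q_{n-1})$. Here $\gamma$ is a geodesic from $x$ to $y$, and $e$ is an edge from $y$ to $z$. As the graph is bipartite, $d(x,z)=d(x,y)-1$. So there is a geodesic from $x$ to $y$ whose last edge is $e^{-1}$, and this is not the last edge of $\gamma$. Suitable terminal segments of these two geodesics form a simple bigon. By Lemma~\ref{lem: ladder}, $\gamma$ has a subpath of length greater than $\ell_m$ in a copy of index $m<n$. Its label is read in both $\Lambda_m$ and $\Lambda_n$, contrary to (S2). This proves the claim.

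It follows that the finitely generated group $K_n$ embeds in $Q_{n-1}$ as an undistorted subgroup. Hence the image of $L$ is quasiconvex, and so it is closed in the profinite topology. Choose a finite quotient of $Q_{n-1}$ that is injective on $B(1,n)$ and separates $L$ from representatives of its finitely many non-trivial cosets in $K_n$. This gives $\psi$.
\end{proof}

\subsection{A partition of unity adapted to the relators}\label{subsec: partition}~\\
By a \emph{cell} we mean a vertex, an edge or a copy in $\Cay(Q)$. The next result is a form of property A relative to the cells, in the spirit of \cite{DG}. The proof adapts the usual averaging along geodesics in a tree. For classical small cancellation groups, the shape of geodesic bigons and triangles was used by Sledd \cite{Sle} to bound the asymptotic dimension.

\begin{prop}\label{prop: partition}
For every $\eta>0$ there are an integer $D$ and probability measures $\mu_x$, $x\in Q$, on the set of cells such that
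\begin{enumerate}[(i)]
\item every cell in the support of $\mu_x$ meets $B(x,D)$, and
\item $\|\mu_x-\mu_y\|_1\leq\eta$ whenever $x$ and $y$ are adjacent.
\end{enumerate}
\end{prop}
\begin{proof}
Fix $m\geq 2/\eta$. Call a copy \emph{large} if its index exceeds $m$, and \emph{small} otherwise. Let $b\geq1$ bound the number of edges in a small copy, and fix an integer $I\geq 8(b+1)/\eta$.

Let $\gamma$ be a geodesic ending at $1$. By (C1), the intersection of $\gamma$ with a copy $C$ is empty or a subpath. Let $o(\gamma,C)$ be its number of edges. For $\theta\in[1/6,1/3]$ we say that $C$ is \emph{$\theta$-long for $\gamma$} if $o(\gamma,C)\geq\theta g(C)$. Note that $\theta g(C)\geq4\ell(C)$.

Consider the $\theta$-long copies together with those edges of $\gamma$ that lie in no $\theta$-long copy. By (C2), none of the corresponding subpaths of $\gamma$ contains another. Ordering them by their first edges is therefore the same as ordering them by their last edges. The \emph{itinerary} of $\gamma$ is this ordered list, followed by the vertex $1$ repeated infinitely often. If the itinerary contains a large copy, we replace all entries after the first large copy by that copy. The result is the \emph{stopped itinerary}. Let $\mu_{\gamma,\theta}$ be the average of the point masses at its first $I$ entries, and let $\mu_\gamma$ be the average of $\mu_{\gamma,\theta}$ over $\theta\in[1/6,1/3]$.

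A cell in the support of $\mu_{\gamma,\theta}$ is preceded in the itinerary by fewer than $I$ entries. These are edges or small copies, and they cover $\gamma$ up to the point where it reaches the cell. Hence the cell lies within distance $D:=Ib$ of the initial vertex of $\gamma$.

We claim that
\begin{equation}\label{eq: two geodesics}
\|\mu_\gamma-\mu_{\gamma'}\|_1\leq\eta/2
\end{equation}
in each of the following situations:
\begin{enumerate}[(a)]
\item $\gamma=e\gamma'$ for an edge $e$;
\item $\gamma=\alpha\tau$ and $\gamma'=\beta\tau$ for a simple bigon $\alpha,\beta$.
\end{enumerate}
Call a copy \emph{unstable at $\theta$} if it is $\theta$-long for exactly one of $\gamma$ and $\gamma'$. We first show that at most one copy $C_0$ is ever unstable, and that
\begin{equation}\label{eq: overlap}
|o(\gamma,C_0)-o(\gamma',C_0)|\leq\ell(C_0).
\end{equation}

In situation (a), an unstable copy contains $e$ and is $1/6$-long for $\gamma$. There is at most one such copy, and the difference in \eqref{eq: overlap} equals $1$.

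In situation (b), let $C_1,\dots,C_k$ be as in Lemma~\ref{lem: ladder}. They cover $\alpha$ and $\beta$, and they are $\theta$-long for both geodesics for every $\theta$. Let $C$ be any other copy. By (C2), $C$ contains none of the paths $\alpha_i$, $\beta_i$, and it shares fewer than $\ell(C)$ edges with each of them. If $C$ contains no edge of $\tau$, then the edges of $\gamma\cap C$ lie in at most two of the $\alpha_i$. Thus $o(\gamma,C)<2\ell(C)$, the same holds for $\gamma'$, and $C$ is never long. If $C$ contains an edge of $\tau$, then the edges it shares with $\alpha$ lie in $\alpha_k$, and those it shares with $\beta$ lie in $\beta_k$. This gives \eqref{eq: overlap} for $C$. If, moreover, $C$ is unstable at some $\theta$, then it contains an edge of $\alpha$ or $\beta$. It then contains an initial segment of $\tau$ of length at least $g(C)/6-\ell(C)\geq\ell(C)$. By (C2), at most one copy has this last property.

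We now compare the itineraries in both situations. If no copy is unstable at $\theta$, they agree, except possibly for the entry $e$ in (a). If $C_0$ is small and unstable at $\theta$, one itinerary arises from the other by deleting $C_0$ and inserting at most $b$ edges. Inserting or deleting one edge or small copy changes $\mu_{\gamma,\theta}$ by at most $2/I$. Finally, if $C_0$ is large, then by \eqref{eq: overlap} it is unstable only for $\theta$ in an interval of length at most $\ell(C_0)/g(C_0)\leq1/(24m)$. Altogether,
\[
\|\mu_\gamma-\mu_{\gamma'}\|_1\leq\frac{2(b+1)}{I}+2\cdot\frac{6}{24m}\leq\frac{\eta}{2},
\]
which is \eqref{eq: two geodesics}.

For each $x\neq1$ choose an edge from $x$ to a vertex closer to $1$. Following these edges gives a geodesic $\gamma_x$ from $x$ to $1$. Put $\mu_x:=\mu_{\gamma_x}$, so that (i) holds. Let $e$ be an edge from $x$ to $y$. As the graph is bipartite, we may assume $|x|=|y|+1$, so that $e\gamma_y$ is a geodesic. The paths $\gamma_x$ and $e\gamma_y$ coincide from their first common vertex after $x$ onwards. Hence they are equal or are in situation (b), while $e\gamma_y$ and $\gamma_y$ are in situation (a). Now (ii) follows from \eqref{eq: two geodesics}.
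\end{proof}

\section{Positive matrices on covers of finite graphs}\label{sec: covers}
\subsection{Local matrices}\label{subsec: local}~\\
We consider matrices $T=(T(y,z))$ indexed by the vertices of a connected graph of bounded degree, with entries in $\C$ or in $M_n(\C)$. We say that $T$ has \emph{propagation at most $r$} if $T(y,z)=0$ whenever $d(y,z)>r$. A matrix is \emph{supported on} a set $Z$ if its entries vanish outside $Z\times Z$. Scalars stand for multiples of the identity matrix.

\begin{definition}\label{def: local}
A matrix $T$ is \emph{$\rho$-local} if $T=\sum_vT_v$, where $v$ runs over the vertices and $T_v$ is a positive semidefinite matrix supported on $B(v,\rho)$.
\end{definition}

\begin{lemma}\label{lem: local}
The following hold for scalar matrices on the Cayley graph of a finitely generated group.
\begin{enumerate}[(i)]
\item If $T$ is $\rho$-local and $\phi$ is a real diagonal matrix, then $\phi T\phi$ is $\rho$-local. An entrywise convergent sum of $\rho$-local matrices is $\rho$-local.
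\item If $E$ is Hermitian, has propagation at most $r$, and has entries of modulus at most $c$, then $E+c|B(1,r)|$ is $r$-local.
\item If $T$ is $\rho$-local with diagonal entries at most $c$, then $T=\sum_{s\in B(1,\rho)}R_s^*R_s$, where each $R_s$ has propagation at most $\rho$ and entries of modulus at most $c^{1/2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first part of (i) is clear. For the second, note that a series of positive semidefinite matrices on a fixed finite set converges as soon as its diagonal does. For (ii), take for each pair $g\neq h$ the positive semidefinite matrix supported on $\{g,h\}$ with off-diagonal entries $E(g,h)$, $E(h,g)$ and both diagonal entries equal to $|E(g,h)|$. Subtracting all of these from $E+c|B(1,r)|$ leaves a non-negative diagonal matrix. For (iii), put $R_s(v,h):=T_v^{1/2}(vs,h)$, and note that $|R_s(v,h)|^2\leq T_v(h,h)\leq c$.
\end{proof}

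\subsection{A Fej\'er--Riesz theorem for deep covers}\label{subsec: FR}~\\
Let $\Theta$ be a finite connected graph with fundamental group $K$ and universal cover $\TT$. Fix $n\geq1$ and a set $\Delta$ of representatives for the $K$-orbits of vertices in $\TT$.

\begin{notation}\label{notation: hat}
Let $V_r$ be the finite-dimensional real vector space of $K$-invariant Hermitian matrices on $\TT$ with entries in $M_n(\C)$ and propagation at most $2r$. For $T\in V_r$ put
\[
\widehat T:=\Big(\sum_{k\in K}T(y,kz)\otimes k\Big)_{y,z\in\Delta}\in M_{n|\Delta|}(\C)\otimes C^*(K),
\]
where $C^*(K)$ is the full group $C^*$-algebra.
\end{notation}

\noindent Let $\sigma$ be a unitary representation of $K$ on $\HH$, and let $\xi$ be an equivariant function from the vertices of $\TT$ to $\C^n\otimes\HH$. Then
\begin{equation}\label{eq: form}
\big\langle(\id\otimes\sigma)(\widehat T)\,\xi|_\Delta,\,\xi|_\Delta\big\rangle=\sum_{y\in\Delta}\sum_{z\in\TT}\langle T(y,z)\xi(z),\xi(y)\rangle.
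\end{equation}
The next lemma is a version for graphs of the factorisation and extension theorems for free groups due to McCullough \cite{McC} and Bakonyi and Timotin \cite{BT}. We give a proof because we need the bound in terms of the metric of $\TT$.

\begin{lemma}\label{lem: FR}
Let $T\in V_r$ satisfy $\widehat T\geq0$, and let $\varepsilon>0$. Then $T+\varepsilon$ is $r$-local, with a decomposition satisfying $T_{kv}(ky,kz)=T_v(y,z)$ for all $k\in K$.
\end{lemma}
\begin{proof}
The matrices admitting such a decomposition form a convex cone in $V_r$. Suppose that $T+\varepsilon$ lies outside it. Then there is a non-zero $W\in V_r$ such that the functional
\[
\omega(R):=\sum_{y\in\Delta}\sum_{z\in\TT}\tr\big(R(y,z)W(z,y)\big)
\]
is non-negative on the cone and $\omega(T+\varepsilon)\leq0$. If $R$ is the sum of the $K$-translates of a positive semidefinite matrix $R_0$ supported on $B(v,r)$, then $\omega(R)$ is the trace of $R_0W$. Hence $W$ is positive semidefinite on every ball of radius $r$.

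For each vertex $v$ we therefore have a Hilbert space $\HH_v$ spanned by the ranges of operators $\xi_v(y):\C^n\to\HH_v$, $y\in B(v,r)$, with $\xi_v(y)^*\xi_v(z)=W(y,z)$. For adjacent $v$ and $w$, let $J_{wv}:\HH_v\to\HH_w$ be the partial isometry that satisfies $J_{wv}\xi_v(y)=\xi_w(y)$ for $y\in B(v,r)\cap B(w,r)$ and vanishes on the orthogonal complement of the ranges of these $\xi_v(y)$. For general $v$ and $w$, let $J_{wv}$ be the product of these maps along the geodesic from $v$ to $w$, with $J_{vv}=1$. Then $J_{vw}=J_{wv}^*$.

The operator matrix $(J_{wv})$ is positive on every finite subtree, by induction on the number of vertices. Indeed, let $w$ be a leaf attached to $v$. The value of the quadratic form at $(\dots,\zeta_v,\zeta_w)$ is its value on the smaller tree at $(\dots,\zeta_v+J_{vw}\zeta_w)$, plus $\|\zeta_w\|^2-\|J_{vw}\zeta_w\|^2$. Consequently,
\[
\widetilde W(y,z):=\xi_y(y)^*J_{yz}\,\xi_z(z)
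\]
is a positive definite kernel on $\TT$. It is $K$-invariant because the construction is canonical. If $d(y,z)\leq2r$, choose $v$ on the geodesic between $y$ and $z$ within distance $r$ of both. Then
\[
\widetilde W(y,z)=(J_{vy}\xi_y(y))^*J_{vz}\xi_z(z)=\xi_v(y)^*\xi_v(z)=W(y,z).
\]

We can thus write $\widetilde W(y,z)=\zeta(y)^*\zeta(z)$, where $\zeta(y):\C^n\to\HH$ and $\zeta(ky)=\sigma(k)\zeta(y)$ for a unitary representation $\sigma$ of $K$. Regard $\xi(y):=\zeta(y)^*$ as a vector in $\C^n\otimes\overline{\HH}$. Then $\omega(T)$ is the right-hand side of \eqref{eq: form} for the conjugate representation, so $\omega(T)\geq0$. Since $\widetilde W$ is non-zero, we also have $\omega(1)>0$. This contradicts $\omega(T+\varepsilon)\leq0$.
\end{proof}

\begin{prop}\label{prop: deep}
There is a normal subgroup $L(\Theta,n)$ of finite index in $K$ with the following property. Let $L\subset L(\Theta,n)$ be a normal subgroup of finite index in $K$, and let $\widetilde\Theta:=L\backslash\TT$. If $1\leq r\leq n$ and $A$ is a $K/L$-invariant positive contraction on $\ell^2(\widetilde\Theta)\otimes\C^n$ of propagation at most $r$, then $A+1/n$ is $r$-local.
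\end{prop}
\begin{proof}
Let $\mathcal E$ be the set of those $T\in V_n$ whose entries have norm at most $1$ and for which the spectrum of $\widehat T$ meets $(-\infty,-1/(2n)]$. This set is compact. By \cite[Theorem 2.2]{LS}, the direct sum of the unitary representations of the free group $K$ with finite image is faithful on $C^*(K)$. So for each $T\in\mathcal E$ there is a finite quotient of $K$ over which the image of $\widehat T$ is not positive. The same quotient works in a neighbourhood of $T$. By compactness, there is a single finite quotient $K/L(\Theta,n)$ that works for all $T\in\mathcal E$. Since $K$ is residually finite, we may shrink $L(\Theta,n)$ so that its non-trivial elements move every vertex of $\TT$ by more than $4n$.

Let $L$, $r$ and $A$ be as in the statement. Define $T\in V_r$ by $T(y,z):=A(Ly,Lz)$ if $d(y,z)\leq r$, and $T(y,z):=0$ otherwise. Then $A(Ly,Lz)=\sum_{l\in L}T(y,lz)$. Hence $A$ is unitarily equivalent to the image of $\widehat T$ in the regular representation of $K/L$. So the image of $\widehat T$ over $K/L$ is positive, and therefore so is its image over $K/L(\Theta,n)$. Thus $T\notin\mathcal E$, which gives $\widehat T+1/(2n)\geq0$. By Lemma~\ref{lem: FR}, $T+1/n$ has a $K$-equivariant $r$-local decomposition. Balls of radius $r$ in $\TT$ map bijectively onto balls of radius $r$ in $\widetilde\Theta$, so this decomposition descends to one of $A+1/n$.
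\end{proof}

\section{An extension by finite normal subgroups}\label{sec: group}
\noindent We now choose admissible covers $\Theta_n$ and homomorphisms $\psi_n$ from $F$ onto finite groups $P_n$ by induction. Suppose that this has been done for all indices $m<n$. The free group $\pi_1(\Lambda_n)$ is residually finite. So it has a normal subgroup of finite index that is contained in $\bigcap_{m<n}\ker\psi_m$ and defines a cover of girth at least $24n\ell_n$. Let $\Theta_n$ be the $\Z/2$-homology cover of this cover. Then obtain $\psi_n$ by applying Lemma~\ref{lem: separable} to the subgroup $L(\Theta_n,n)$ of $K_n$ from Proposition~\ref{prop: deep}. These choices satisfy:
\begin{enumerate}
\item[(P1)] $\psi_n(K_m)=\{1\}$ for all $m\neq n$;
\item[(P2)] $K_n\cap\ker\psi_n\subset L(\Theta_n,n)$;
\item[(P3)] $\psi_n(w)\neq1$ if $w\in F$ has length at most $n$ and is non-trivial in $Q$.
\end{enumerate}

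\begin{definition}\label{def: G}
Let $G$ be the image of $F$ in $Q\times\prod_nP_n$ under the product of the quotient map and the maps $\psi_n$. We write $g\mapsto\bar g$ for the projection $G\to Q$, and $N$ for its kernel.
\end{definition}

\noindent The map $\Cay(G)\to\Cay(Q)$ is a normal covering whose deck group is $N$, acting by left multiplication. A \emph{lift} of a copy $C$ is a connected component of its preimage.

\begin{lemma}\label{lem: G}
The group $G$ is finitely generated and residually finite. Moreover:
\begin{enumerate}[(i)]
\item $N=\bigoplus_nN_n$, where $N_n\leq P_n$ is a finite normal subgroup of $G$.
\item Let $\widetilde C$ be a lift of a copy $C$ of index $n$. Then $\widetilde C\to C\cong\Theta_n$ is the normal cover given by $K_n\cap\ker\psi_n$, and its deck group is a subgroup of $N_n$ acting by left multiplication.
\end{enumerate}
\end{lemma}
\begin{proof}
By (P3), the projection $G\to\prod_nP_n$ is injective, so $G$ is residually finite. By (P1), the image of $K_n$ in $G$ is the subgroup $\psi_n(K_n)$ of the factor $P_n$. Its normal closure $N_n$ in $G$ lies in the same factor. Since $N$ is the image of the normal closure of $\bigcup_nK_n$, we get (i).

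For (ii), let $g\in\widetilde C$ lie over the base vertex of $\Theta_n$. A loop with label $k\in K_n$ lifts to a path from $g$ to $g\psi_n(k)$. This identifies the cover, and shows that its deck group is $g\psi_n(K_n)g^{-1}\subset N_n$.
\end{proof}

\section{\texorpdfstring{Weak containment theorem for $G$-injective algebras}{Weak containment theorem for G-injective algebras}}\label{sec: wc}
\noindent From now on $G$, $N$ and $Q$ are as in Definition~\ref{def: G}. Recall that a unital $G$-$C^*$-algebra is \emph{$G$-injective} if equivariant unital completely positive maps into it extend along equivariant unital embeddings.

\begin{thm}\label{thm: wc}
Let $X$ be a non-empty compact Hausdorff $G$-space on which $N$ acts trivially.
\begin{enumerate}[(1)]
\item The action of $G$ on $X$ is not amenable.
\item If $C(X)$ is $G$-injective, then $C(X)\rtimes_{\max}G\to C(X)\rtimes_rG$ is an isomorphism.
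\end{enumerate}
\end{thm}

\noindent The triviality of the action of $N$ is used through the fact that the regular representations of $C(X)\rtimes_rG$ consist of \emph{$N$-invariant} matrices, that is, matrices with $T(\nu g,\nu h)=T(g,h)$ for all $\nu\in N$. The main step is the following statement about such matrices. It is essential that $\rho$ does not depend on $T$.

\begin{prop}\label{prop: uniform}
For every $r\geq1$ and $\varepsilon>0$ there is $\rho$ such that $T+\varepsilon$ is $\rho$-local for every $N$-invariant positive contraction $T$ on $\ell^2(G)$ of propagation at most $r$.
\end{prop}

\noindent We first treat one cell at a time. For a cell $C$ and an integer $D\geq0$, let $U_{C,D}$ be the set of those $g\in G$ for which $\bar g$ lies within distance $D$ of $C$. We write $T|_Z$ for the compression of a matrix $T$ to a set $Z$, extended by zero.

\begin{lemma}\label{lem: one cell}
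For all $r\geq1$, $D\geq0$ and $\varepsilon>0$ there is $\rho$ such that $(T+\varepsilon)|_{U_{C,D}}$ is $\rho$-local for every cell $C$ and every $T$ as in Proposition~\ref{prop: uniform}.
\end{lemma}
\begin{proof}
Put $r':=2D+r$. By Lemma~\ref{lem: G}, there is $m$ such that the finite normal subgroup $M:=N_1\cdots N_m$ contains $N\cap B(1,2r')$. Fix
\[
n_0\geq\max\{m,\ r',\ |M|\,|B(1,D)|,\ 1/\varepsilon\}.
\]

Suppose first that $C$ is a vertex, an edge, or a copy of index at most $n_0$. Then $U_{C,D}\subset N\cdot B(g,D')$ for some $g\in G$, where $D'$ does not depend on $C$. Let $M'\subset N$ be a finite normal subgroup of $G$ containing $N\cap B(1,2D'+r)$. If $\nu,\nu'\in N$ and the balls $\nu B(g,D')$ and $\nu'B(g,D')$ are within distance $r$ of each other, then $g^{-1}\nu^{-1}\nu'g\in M'$, and so $\nu M'=\nu'M'$. Hence $(T+\varepsilon)|_{U_{C,D}}$ is block diagonal, with positive blocks supported on the sets
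\[
\nu M'B(g,D')=\nu gM'B(1,D').
\]
It is therefore $\rho$-local for $\rho\geq D'+\max_{\kappa\in M'}|\kappa|$.

Now let $C$ be a copy of index $n>n_0$. Let $\widetilde C$ be a lift of $C$, with path metric $d_{\widetilde C}$ and deck group $H\subset N_n$. Put
\[
Z:=\{\kappa as\mid\kappa\in M,\ a\in\widetilde C,\ s\in B(1,D)\}.
\]
Then $Z$ is invariant under the subgroup $MH$ of $N$, and $NZ=U_{C,D}$. We claim that for $z=\kappa as$ and $z'=\kappa'a's'$ in $Z$ and $\nu\in N$,
\begin{equation}\label{eq: key}
d(z,\nu z')\leq r\ \Longrightarrow\ \nu\in Mh\ \text{ and }\ d_{\widetilde C}(a,ha')\leq r'\ \text{ for some }h\in H.
\end{equation}
Indeed, the hypothesis gives $d(\kappa a,\nu\kappa'a')\leq r'$, and so $d(\bar a,\bar a')\leq r'$. By (C1), $\bar a$ and $\bar a'$ are joined in $C$ by a path of length at most $r'$. Its lift starting at $a$ ends at $ha'$ for some $h\in H$. Then $d(\kappa ha',\nu\kappa'a')\leq2r'$. So $(\kappa ha')^{-1}\nu\kappa'a'$ belongs to $N\cap B(1,2r')\subset M$. Since $M$ is normal, $\nu\in Mh$, and \eqref{eq: key} follows.

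By \eqref{eq: key}, the sets $\nu Z$ for $\nu\in N/MH$ are at mutual distance greater than $r$. Since $T$ is $N$-invariant, $(T+\varepsilon)|_{U_{C,D}}$ is the direct sum of translates of $(T+\varepsilon)|_Z$. It remains to treat this one block.

The group $H$ acts freely on $Z$. So we can choose an $H$-equivariant map $p:Z\to\widetilde C$ with $z\in Mp(z)B(1,D)$ for all $z\in Z$. Its fibres have at most $|M|\,|B(1,D)|\leq n$ elements. As $H$ acts freely on $\widetilde C$, the map $p$ is the first coordinate of an $H$-equivariant injection $Z\to\widetilde C\times\{1,\dots,n\}$. Transport $T|_Z$ along this injection and extend it by zero. This gives an $H$-invariant positive contraction $A$ on $\ell^2(\widetilde C)\otimes\C^n$. Since $n>m$, we have $M\cap H=\{1\}$. Hence \eqref{eq: key} with $\nu=1$ shows that $A$ has propagation at most $r'\leq n$ with respect to $d_{\widetilde C}$.

By (P2), Lemma~\ref{lem: G} and Proposition~\ref{prop: deep}, $A+1/n$ is $r'$-local on $\widetilde C$. As $1/n\leq\varepsilon$, so is $A+\varepsilon$. Compressing to the image of $Z$ writes $(T+\varepsilon)|_Z$ as a sum of positive semidefinite matrices supported on the sets $p^{-1}(B_{\widetilde C}(a,r'))$, $a\in\widetilde C$. Since $Mp(z)=p(z)M$, such a set lies in the ball $B(a,\rho)$ of $G$ as soon as $\rho\geq r'+D+\max_{\kappa\in M}|\kappa|$. Neither lower bound on $\rho$ depends on $C$ or $T$.
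\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: uniform}]
Apply Proposition~\ref{prop: partition} with $\eta:=\varepsilon/(r|B(1,r)|)$, where the ball is taken in $G$, to obtain $D$ and $(\mu_x)_{x\in Q}$. For a cell $C$, let $\phi_C$ be the diagonal matrix with entries $\phi_C(g):=\mu_{\bar g}(C)^{1/2}$. Then $\phi_C$ is supported on $U_{C,D}$, and $\sum_C\phi_C^2=1$. If $d(g,h)\leq r$, then
\[
0\leq1-\sum_C\phi_C(g)\phi_C(h)=\frac12\sum_C\big(\phi_C(g)-\phi_C(h)\big)^2\leq\frac12\|\mu_{\bar g}-\mu_{\bar h}\|_1\leq\frac{r\eta}{2}.
\]
Hence the Hermitian matrix $E:=T-\sum_C\phi_CT\phi_C$ has propagation at most $r$ and entries of modulus at most $r\eta/2$. We have
\[
T+\varepsilon=\Big(E+\frac\varepsilon2\Big)+\sum_C\phi_C\Big(T+\frac\varepsilon2\Big)\Big|_{U_{C,D}}\phi_C .
\]
The first summand is $r$-local by Lemma~\ref{lem: local}~(ii). The second is $\rho$-local, with $\rho$ independent of $T$, by Lemma~\ref{lem: one cell} and Lemma~\ref{lem: local}~(i). Taking $\rho\geq r$ finishes the proof.
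\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: wc}]
By (C1), $\Cay(Q)$ contains isometric copies of the graphs $\Theta_n$. These are regular of a fixed degree at least $3$, and their girths tend to infinity. By \cite{Wil1}, $Q$ does not have property A. So $Q$ has no amenable action on a non-empty compact space, see \cite[Chapter 5]{BO}. If $G$ acted amenably on $X$, then composing approximately equivariant maps $X\to\operatorname{Prob}(G)$ with the push-forward $\operatorname{Prob}(G)\to\operatorname{Prob}(Q)$ would show that $Q$ acts amenably on $X$. This proves (1).

For (2), let $\BB:=\ell^\infty(X\times G)$, with the action $(s\cdot f)(x,g)=f(x,gs)$. The formula $\iota(f)(x,g):=f(g^{-1}x)$ defines an equivariant unital embedding $\iota:C(X)\to\BB$. We use the same letter for the induced embedding of algebraic crossed products. To an element $b=\sum_sb_su_s$ of the algebraic crossed product of $\BB$ we associate the matrices
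\[
b^x(g,h):=b_{g^{-1}h}(x,g),\qquad x\in X.
\]
This is a $*$-isomorphism onto the algebra of all families of matrices on $G$, indexed by $X$, with uniformly bounded entries and uniformly bounded propagation. For each $x$, the map $a\mapsto\iota(a)^x$ is unitarily equivalent to the regular representation induced from evaluation at $x$. Its entries are $\iota(a)^x(g,h)=a_{g^{-1}h}(g^{-1}x)$. So $\iota(a)^x$ is $N$-invariant, because $N$ fixes $x$.

Let $a$ belong to the algebraic crossed product of $C(X)$ and satisfy $\|a\|_r\leq1$, and let $\varepsilon>0$. The matrices $\iota(1-a^*a)^x$ are $N$-invariant positive contractions with a common bound on their propagation. By Proposition~\ref{prop: uniform}, there is a single $\rho$ such that $\iota(1+\varepsilon-a^*a)^x$ is $\rho$-local for every $x$. The bounds in Lemma~\ref{lem: local}~(iii) are then uniform in $x$, and we obtain
\begin{equation}\label{eq: sos}
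\iota(1+\varepsilon-a^*a)=\sum_{s\in B(1,\rho)}c_s^*c_s
\end{equation}
for suitable elements $c_s$ of the algebraic crossed product of $\BB$.

Since $C(X)$ is $G$-injective, there is an equivariant unital completely positive map $\Phi:\BB\to C(X)$ with $\Phi\circ\iota=\id$. Applying $\Phi$ to coefficients defines a completely positive map $\BB\rtimes_{\max}G\to C(X)\rtimes_{\max}G$, see \cite[\S 4]{BEW2}. By \eqref{eq: sos}, $1+\varepsilon-a^*a$ is positive in $C(X)\rtimes_{\max}G$. As $\varepsilon$ was arbitrary, $\|a\|_{\max}\leq1$. Hence the two norms agree.
\end{proof}

\begin{remark}\label{rmk: inj}
Injectivity was not needed for \eqref{eq: sos}. Thus for every compact $Q$-space $X$, the maximal injective crossed product $C(X)\rtimes_{\mathrm{inj}}G$ of Buss, Echterhoff and Willett \cite{BEW1} coincides with $C(X)\rtimes_rG$.
\end{remark}

\section{Applications}\label{sec: applications}
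\subsection{The Furstenberg boundary}~\\
The Furstenberg boundary $\partial_F\Gamma$ of a discrete group $\Gamma$ is its universal minimal strongly proximal compact space. We use three known facts. Amenable normal subgroups of $\Gamma$ act trivially on $\partial_F\Gamma$ \cite{Fur}. The algebra $C(\partial_F\Gamma)$ is $\Gamma$-injective \cite{KK}. Finally, $\Gamma$ is exact if and only if its action on $\partial_F\Gamma$ is amenable \cite[Theorem 1.1]{KK}.

\begin{thm}\label{thm: Furstenberg}
The finitely generated residually finite group $G$ is not exact, and its action on $\partial_FG$ is not amenable. Nevertheless, the canonical map
\[
C(\partial_FG)\rtimes_{\max}G\longrightarrow C(\partial_FG)\rtimes_rG
\]
is an isomorphism.
\end{thm}
\begin{proof}
By Lemma~\ref{lem: G}, the normal subgroup $N$ is locally finite, so it acts trivially on $\partial_FG$. Both parts of Theorem~\ref{thm: wc} therefore apply. Since the action is not amenable, $G$ is not exact.
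\end{proof}

\begin{remark}
The action in Theorem~\ref{thm: Furstenberg} is not faithful, and its kernel is what makes the argument work. The proof gives no information on groups with trivial amenable radical, or on the action of $G$ on $\beta G$.
\end{remark}

\subsection{Poisson boundaries}~\\
A probability measure $\mu$ on $G$ is \emph{non-degenerate} if its support generates $G$ as a semigroup. Let $P_\mu f(g):=\sum_sf(gs)\mu(s)$ be its Markov operator on $\ell^\infty(G)$, and let $\Omega_\mu$ be its Poisson boundary, equipped with the harmonic measure. The Poisson transform is an equivariant unital order isomorphism from $L^\infty(\Omega_\mu)$ onto the space of bounded functions fixed by $P_\mu$. We regard $L^\infty(\Omega_\mu)$ as a commutative $G$-$C^*$-algebra.

\begin{thm}\label{thm: Poisson}
For every non-degenerate probability measure $\mu$ on $G$, the canonical map of $C^*$-crossed products
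\[
L^\infty(\Omega_\mu)\rtimes_{\max}G\longrightarrow L^\infty(\Omega_\mu)\rtimes_rG
\]
is an isomorphism, although the action of $G$ on the spectrum of $L^\infty(\Omega_\mu)$ is not topologically amenable.
\end{thm}
\begin{proof}
We check the hypotheses of Theorem~\ref{thm: wc}. A point-weak$^*$ cluster point of the Ces\`aro means of $P_\mu$ is an equivariant unital positive projection of $\ell^\infty(G)$ onto the fixed functions. Positive maps between commutative $C^*$-algebras are completely positive. Hence $L^\infty(\Omega_\mu)$ is an equivariant retract of $\ell^\infty(G)$. The latter is $G$-injective \cite[\S 4]{BEW2}, and therefore so is $L^\infty(\Omega_\mu)$.

It is well known that finite normal subgroups act trivially on $\Omega_\mu$, and the argument is short. Let $\lambda$ be the uniform probability measure on $N_n$. It is central in $\ell^1(G)$, so $P_\lambda$ commutes with $P_\mu$. By non-degeneracy, some convex combination $\mu'$ of convolution powers of $\mu$ satisfies $\mu'\geq c\lambda$ with $c>0$. If $P_\mu f=f$, then $h:=f-P_\lambda f$ satisfies $P_{\mu'}h=h$ and $P_\lambda h=0$. Thus
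\[
\|h\|_\infty=\|(P_{\mu'}-cP_\lambda)h\|_\infty\leq(1-c)\|h\|_\infty,
\]
so $h=0$. Hence $f$ is constant on the cosets $gN_n=N_ng$. As $n$ was arbitrary, $N$ acts trivially on $L^\infty(\Omega_\mu)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ago} I.~Agol, \emph{The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves and J.~Manning, Doc. Math. \textbf{18} (2013), 1045--1087.

\bibitem{AF} V.~Alekseev and M.~Finn-Sell, \emph{Non-amenable principal groupoids with weak containment}, Int. Math. Res. Not. IMRN (2018); arXiv:1606.07499.

\bibitem{AD} C.~Anantharaman-Delaroche, \emph{Some remarks about the weak containment property for groupoids and semigroups}, arXiv:1604.01724.

\bibitem{AT} G.~Arzhantseva and R.~Tessera, \emph{Admitting a coarse embedding is not preserved under group extensions}, Int. Math. Res. Not. IMRN (2019).

\bibitem{BT} M.~Bakonyi and D.~Timotin, \emph{Extensions of positive definite functions on free groups}, J. Funct. Anal. \textbf{246} (2007), 31--49.

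\bibitem{BO} N.~P.~Brown and N.~Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Graduate Studies in Mathematics 88, Amer. Math. Soc., 2008.

\bibitem{BEW1} A.~Buss, S.~Echterhoff and R.~Willett, \emph{The maximal injective crossed product}, Ergodic Theory Dynam. Systems \textbf{40} (2020); arXiv:1808.06804.

\bibitem{BEW2} A.~Buss, S.~Echterhoff and R.~Willett, \emph{Injectivity, crossed products, and amenable group actions}, in: $K$-theory in algebra, analysis and topology, Contemp. Math. 749, Amer. Math. Soc., 2020; arXiv:1904.06771.

\bibitem{DG} M.~Dadarlat and E.~Guentner, \emph{Uniform embeddability of relatively hyperbolic groups}, J. Reine Angew. Math. \textbf{612} (2007), 1--15.

\bibitem{FLZ} B.~Fu, K.~Li and J.~Zhang, \emph{Quasi-locality and weak containment for Roe algebras}, arXiv:2611.21255.

\bibitem{Fur} A.~Furman, \emph{On minimal, strongly proximal actions of locally compact groups}, Israel J. Math. \textbf{136} (2003), 173--187.

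\bibitem{GS} D.~Gruber and A.~Sisto, \emph{Infinitely presented graphical small cancellation groups are acylindrically hyperbolic}, Ann. Inst. Fourier \textbf{68} (2018); arXiv:1408.4488.

\bibitem{HW} F.~Haglund and D.~T.~Wise, \emph{Special cube complexes}, Geom. Funct. Anal. \textbf{17} (2008), 1551--1620.

\bibitem{HLS} N.~Higson, V.~Lafforgue and G.~Skandalis, \emph{Counterexamples to the Baum--Connes conjecture}, Geom. Funct. Anal. \textbf{12} (2002), 330--354.

\bibitem{KK} M.~Kalantar and M.~Kennedy, \emph{Boundaries of reduced $C^*$-algebras of discrete groups}, J. Reine Angew. Math. \textbf{727} (2017), 247--267.

\bibitem{LS} A.~Lubotzky and Y.~Shalom, \emph{Finite representations in the unitary dual and Ramanujan groups}, in: Discrete geometric analysis, Contemp. Math. 347, Amer. Math. Soc., 2004, 173--189.

\bibitem{Mat} M.~Matsumura, \emph{A characterization of amenability of group actions on $C^*$-algebras}, J. Operator Theory \textbf{72} (2014), 41--47.

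\bibitem{McC} S.~McCullough, \emph{Factorization of operator-valued polynomials in several non-commuting variables}, Linear Algebra Appl. \textbf{326} (2001), 193--203.

\bibitem{Neu} B.~H.~Neumann, \emph{Some remarks on infinite groups}, J. London Math. Soc. \textbf{12} (1937), 120--127.

\bibitem{Osa1} D.~Osajda, \emph{Small cancellation labellings of some infinite graphs and applications}, Acta Math. \textbf{225} (2020), 159--191.

\bibitem{Osa2} D.~Osajda, \emph{Residually finite non-exact groups}, Geom. Funct. Anal. \textbf{28} (2018), 509--517; arXiv:1703.03791.

\bibitem{Sle} L.~Sledd, \emph{Assouad--Nagata dimension of finitely generated $C'(1/6)$ groups}, preprint.

\bibitem{Str} R.~Strebel, \emph{Small cancellation groups}, appendix to: Sur les groupes hyperboliques d'apr\`es Mikhael Gromov, Progr. Math. 83, Birkh\"auser, 1990, 227--273.

\bibitem{Wil1} R.~Willett, \emph{Property A and graphs with large girth}, J. Topol. Anal. \textbf{3} (2011), 377--384.

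\bibitem{Wil2} R.~Willett, \emph{A non-amenable groupoid whose maximal and reduced $C^*$-algebras are the same}, M\"unster J. Math. \textbf{8} (2015), 241--252.

\end{thebibliography}

\end{document}
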